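# The Baumslag–Gersten group has the largest Dehn function of any one-relator group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dehn function of every finitely generated one-relator group is bounded by a tower of exponentials of height $\log_2 n+O(1)$. This proves Gersten's conjecture that the Baumslag–Gersten group has the largest Dehn function among one-relator groups. The same sharp bound holds for the distortion of Magnus subgroups.

## 1. Introduction

Put $\mathrm{tow}(0)=1$ and $\mathrm{tow}(j+1)=2^{\mathrm{tow}(j)}$. Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$. Gersten [Ge] showed that the Dehn function of
$$BG=\langle a,t\mid (tat^{-1})a(tat^{-1})^{-1}=a^2\rangle$$
outgrows every tower of fixed height. Platonov [Pl] showed that it is equivalent to $\mathrm{tow}(\lfloor\log_2 n\rfloor)$. Gersten conjectured that no one-relator group has a larger Dehn function. The conjecture is recorded in [MUW], [PU] and [Gi].

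**Previous results.** To my knowledge, the best upper bound for arbitrary one-relator groups is Bernasconi's bound by Ackermann's function [Be]. Linear bounds are known for groups with torsion [Ne] and for groups with negative immersions [Li1]. The recent preprint [OA] proves hyperbolicity in the absence of Baumslag–Solitar subgroups. That is a different conjecture of Gersten, and we do not use it.

We prove the following.

**Theorem A.** *For every finite one-relator presentation $G=\langle X\mid r\rangle$ there is a constant $c$ such that*
$$\mathrm{Dehn}_G(n)\le \mathrm{tow}(\lfloor\log_2 n\rfloor+c)\qquad(n\ge 1).$$
*In particular, $\mathrm{Dehn}_G\preceq \mathrm{Dehn}_{BG}$.*

**Theorem B.** *The same bound holds for the distortion of every Magnus subgroup of $G$.*

Both bounds are attained in $BG$, the second by $\langle a\rangle$.

**Method.** Our bookkeeping resembles that in Gillis's work on conjugator length in $BG$ [Gi]. There, rewriting in the generators $t^iat^{-i}$ costs no length, and word length controls the *number* of terms in an expression, however large the terms are. Parallel corridors between two sides of a diagram are handled as a single block.

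We work with the whole Magnus hierarchy. The terms are now words in Magnus subgroups. We give each term a weight, on a scale where doubling the weight exponentiates the length, and show that weights are subadditive up to a constant per term.

At each step of the hierarchy there are two possibilities. If certain Magnus subgroups have no exceptional intersection, blocks of parallel corridors cost nothing and the inequality passes up the hierarchy (§5). Otherwise the group is a graph of CAT(0) groups, where only one exponential can occur, and the induction stops (§6).

## 2. Conventions and cited results

Relators are cyclically reduced. The *area* of an element of $\langle\langle r\rangle\rangle$ is the least number of conjugates of $r^{\pm1}$ whose product it is. A *Magnus word* is a reduced word omitting some generator that occurs in $r$. A *Magnus subgroup* is generated by a set of generators omitting one that occurs in $r$.

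We use Britton's lemma [LS], Bass–Serre theory, basic CAT(0) geometry [BH], and the following results.

* **Freiheitssatz** (Magnus; see [LS]). A Magnus subgroup is free on its given generators.
* If $r$ is a proper power, then $G$ is hyperbolic and its Magnus subgroups are quasiconvex [Ne], [Li2].
* If $r$ is not a proper power, then $G$ is torsion-free of cohomological dimension at most 2 (see [LS]). It is also locally indicable, hence right-orderable (Brodskii; see [Ho1]).
* No nonempty proper subword of $r$ is trivial in $G$ [We].
* If $G$ is right-orderable, multiplication by a nonzero element of $\mathbb CG$ is injective on $\ell^2(G)$ [Ln].
* A finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension at most 2 is free [Bi].

Let $H=\langle Y\mid r\rangle$, and let $\gamma,\delta\in Y$ occur in $r$. Put
$$F_\gamma=\langle Y\setminus\{\gamma\}\rangle,\qquad F_\delta=\langle Y\setminus\{\delta\}\rangle,\qquad F_0=\langle Y\setminus\{\gamma,\delta\}\rangle .$$
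Following Collins [Co], call the pair $(\gamma,\delta)$ *exceptional* if $F_\gamma\cap F_\delta\ne F_0$ in $H$. This requires $\gamma\neq\delta$. The Freiheitssatz gives:

> **(N)** If $(\gamma,\delta)$ is not exceptional, $u$ omits $\gamma$, $v$ omits $\delta$, and $uv=_H1$, then $uv$ is freely trivial.

We need Howie's description of exceptional pairs, which builds on [Co].

**Theorem H** ([Ho2, Theorem C]; see also [Li2, §3]). *If $(\gamma,\delta)$ is exceptional, there are $f\in F_\gamma\setminus F_0$, $g\in F_\delta\setminus F_0$, a group $P=\langle a,b\mid R\rangle$ and nonzero integers $m,n$ such that one of the following holds.*

1. *$r$ is conjugate in $F(Y)$ to $R(f,g)$, and $a^m=b^n$ in $P$.*
2. *$r$ is conjugate in $F(Y)$ to $R(fg,z)$ for some $1\ne z\in F_0$, and $a^{-1}b^ma=b^n$ in $P$.*

## 3. The inductive statement

Define
$$\tau(0)=2,\qquad \tau(n)=\max\{\tau(n-1)^2,\ 2^{\tau(\lfloor n/2\rfloor)}\}\quad(n\ge1).$$
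Then
$$\tau(n+1)\ge\tau(n)^2,\qquad \tau(n+j)\ge 2^j\tau(n),\qquad \tau(2n)\ge 2^{\tau(n)}\ \ (n\ge1).\tag{1}$$

**Lemma 1.** *$\tau(2^j)\le\mathrm{tow}(j+4)$ for all $j\geq 0$.*

*Proof.* By induction, $\log_2\tau(n)\le 2^n\tau(\lfloor n/2\rfloor)$. Since $\tau(n)\ge2^n$, this gives $\log_2\tau(2n)\le\tau(n)^3$. Put $a_j=\tau(2^j)^4$. As $\tau(2^j)\ge4$, we get $a_{j+1}\le2^{a_j}$. Finally, $a_0=256\le\mathrm{tow}(4)$. ∎

**Theorem 2.** *Let $G=\langle X\mid r\rangle$, with $X$ finite and $r$ nontrivial and not a proper power. There is a positive integer $C$ with the following property.*

> **(K)** *Let $k\ge1$, and let $x,y_1,\dots,y_k$ be Magnus words with $x=_Gy_1\cdots y_k$ and $|y_i|\le\tau(n_i)$. Put $N=n_1+\dots+n_k+Ck$. Then*
> $$|x|\le\tau(N),\qquad \mathrm{Area}(y_1\cdots y_kx^{-1})\le 2^{\tau(N)}.$$

The words in (K) may omit different generators.

*Proof of Theorems A and B.* If $|r|\le1$ or $r$ is a proper power, both functions are at most linear. Otherwise $r$ involves at least two generators, so every single letter is a Magnus word.

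Apply (K) to the letters of a word of length $n$, with all $n_i=0$. If the word equals a Magnus word $x$ in $G$, then $|x|\le\tau(Cn)$. If it is trivial in $G$, its area is at most $2^{\tau(Cn)}$. Now use Lemma 1. ∎

The following lemma handles the cases where the induction stops.

**Lemma 3.** *Property (K) holds, for some constant, if there is a positive integer $C$ such that:*

* **(a)** *$\mathrm{Area}(w)\le2^{C|w|}$ for every word $w$ trivial in $G$;*
* **(b)** *if $x,y$ are Magnus words, $u,v$ are arbitrary words, and $x=_Guyv$, then*
$$|x|\le2^{C(|u|+|v|+1)}(|y|+1).$$

*Proof.* Put $n=\sum n_i$. Choose $j$ with $n_j$ maximal and write $y_1\cdots y_k=uy_jv$. Let $n'$ be the largest of the other $n_i$, or $0$ if $k=1$. Then $2n'\le n$ and
$$C(|u|+|v|+1)\le Ck\,\tau(n')\le\tau(n'+Ck).$$
By (b) and (1),
$$|x|\le\tau(2n'+2Ck)\,\tau(n+1)\le\tau(n+2Ck+1).$$
So $y_1\cdots y_kx^{-1}$ has length at most $\tau(n+2Ck+2)$. By (a) and (1), property (K) holds with constant $3C+2$. ∎

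## 4. The Magnus splitting

We prove Theorem 2 by induction on the *complexity*
$$|r|-\#\{\text{generators occurring in }r\}.$$
If some generator occurs exactly once in $r$, then $G$ is free. Finitely generated subgroups of free groups are undistorted, so Lemma 3 applies. Assume from now on that every generator occurring in $r$ occurs at least twice.

We use a form of the Magnus–Moldavanskii splitting that treats all generators alike; compare [Li1]. Let $\phi:F(X)\to\mathbb Z$ be a homomorphism with $\phi(r)=0$. In $\hat F=F(X\sqcup\{t\})$ put
$$\alpha_i=t^i\alpha\, t^{-i-\phi(\alpha)}\qquad(\alpha\in X,\ i\in\mathbb Z).$$
These elements freely generate a subgroup $F_\infty$. We have $\hat F=F_\infty\rtimes\langle t\rangle$, with $t\alpha_it^{-1}=\alpha_{i+1}$.

Each word $w$ in $X$ equals $\tilde w\,t^{\phi(w)}$, where $\tilde w$ is obtained by attaching subscripts to the letters of $w$. In particular $r=\tilde r$ in $\hat F$. The word $\tilde r$ is cyclically reduced and is not a proper power.

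**Lemma 4.** *We can choose $\phi$ so that some generator receives two different subscripts in $\tilde r$.*

*Proof.* Take a circle labelled $r$ and identify equally labelled oriented edges. This gives a graph $\Gamma$ onto which the circle immerses, so $\Gamma$ has no vertex of valence one. If $\Gamma$ were a circle, the immersion would be a covering of degree at least two, and $r$ would be a proper power. Hence $b_1(\Gamma)\ge2$.

Choose an integral 1-cochain $\phi$ on $\Gamma$ that vanishes on $r$ and is not a coboundary. Extend it by zero to the other generators. Give each vertex of the circle the height $\phi(w)$, where $w$ is the corresponding prefix of $r$. The subscript of an edge is the height of its initial vertex, in the positive orientation. If each generator received only one subscript, height would descend to a function on the vertices of $\Gamma$ with coboundary $\phi$, a contradiction. ∎

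Fix such a $\phi$. For $\alpha$ occurring in $r$, let $\alpha^-$ and $\alpha^+$ be the letters $\alpha_i$ of least and greatest subscript in $\tilde r$. For other $\alpha$, put $\alpha^\pm=\alpha_0$. Let $Y$ consist of all the $\alpha_i$ from $\alpha^-$ to $\alpha^+$, for all $\alpha\in X$. Then
$$H=\langle Y\mid\tilde r\rangle$$
has smaller complexity than $G$.

Let $A\le H$ be generated by $Y$ with all the $\alpha^+$ removed, and $B\le H$ by $Y$ with all the $\alpha^-$ removed. By the Freiheitssatz,
$$\hat G:=\langle X,t\mid r\rangle=G*\langle t\rangle$$
is the HNN extension of $H$ in which $t$ conjugates $A$ to $B$ by shifting subscripts.

Killing $t$ shows that areas of words in $X$ may be computed in $\hat F$. The area in $\hat F$ of a word in $Y$ is at most its area over $H$.

The following two propositions, with Lemma 3, complete the induction.

**Proposition 5.** *Suppose that no pair $(\alpha^+,\beta^-)$, with $\alpha,\beta$ occurring in $r$, is exceptional in $H$. If $H$ satisfies (K) with constant $C_H$, then $G$ satisfies (K) with constant $D=2C_H+6$.*

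**Proposition 6.** *If some such pair is exceptional, then $G$ satisfies (a) and (b) of Lemma 3.*

## 5. Proof of Proposition 5

For $w\in F_\infty$, let $\|t^jw\|$ be the reduced length of $w$ in the letters $\alpha_i$. This function on $\hat F$ is subadditive and is unchanged by multiplication by $t^{\pm1}$ on either side. It equals the length on reduced words in $X$ and on reduced words in $Y$.

An *edge word* is a reduced word in the basis of $A$ or in the basis of $B$.

Let $x,y_1,\dots,y_k$ be as in (K), and put $y_{k+1}=x^{-1}$. For each $p$, choose a generator $\alpha(p)$ that occurs in $r$ but not in $y_p$.

### Step 1. A tree of corridors

In $\hat F$, write $y_p$ as a word $W_p$ in $Y\cup\{t\}$ with at most $|y_p|$ letters from $Y$, none of the form $\alpha(p)_i$.

We may assume that $W_p$ contains no pinch. Indeed, suppose $tht^{-1}$ is a subword, where $h$ is a word in $Y$ representing an element of $A$. Since $h$ omits $\alpha(p)^+$, the Freiheitssatz shows that $h$ freely reduces to a word in the basis of $A$. Replace $tht^{-1}$ by the shift of that word. This is an equality in $\hat F$, and it preserves the stated properties. Pinches $t^{-1}ht$ are treated in the same way.

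The word $W_1\cdots W_{k+1}$ is trivial in $\hat G$. Britton's lemma gives a noncrossing pairing of its $t$-letters. Each pair bounds a subword $twt^{-1}$ with $w\in A$ in $\hat G$, or $t^{-1}wt$ with $w\in B$ in $\hat G$. Call the pairs *arcs*; they correspond to $t$-corridors.

No arc has both ends in one $W_p$, since an innermost such arc would be a pinch. An arc has *type* $(p,q)$ if its ends lie in $W_p$ and $W_q$, where $p<q$.

We add some arcs.

* For each $p\le k$, append $t$ to $W_p$ and prepend $t^{-1}$ to $W_{p+1}$. Pair these letters and call the arc a *leaf*.
* Prepend $t$ to $W_1$ and append $t^{-1}$ to $W_{k+1}$. Pair these letters and call the arc the *root*.

Under nesting, the arcs now form a rooted tree whose leaves are exactly the $k$ added leaves. The children $e_1,\dots,e_m$ of a non-leaf arc of type $(p,q)$ have types
$$(p_0,p_1),\dots,(p_{m-1},p_m),\qquad p=p_0<\dots<p_m=q.$$
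Call an arc *branching* if $m\ge2$. There are at most $k-1$ branching arcs.

### Step 2. The size of an arc

Let $e$ have type $(p,q)$ and span the subword $t^\epsilon wt^{-\epsilon}$. Let $c_e^\circ$ be the edge word representing $w$, taken in $A$ if $\epsilon=1$ and in $B$ if $\epsilon=-1$. Let $c_e$ be the edge word equal to $t^\epsilon c_e^\circ t^{-\epsilon}$ in $\hat F$. Let $u_e$ be the prefix of $W_q$ ending with the second end of $e$. Define
$$\mu(e)=\|c_eu_e^{-1}\|.$$
Thus $\mu=0$ on leaves and $\mu(\text{root})=|x|$. We will bound $\mu(e)$ using only $n_p,\dots,n_{q-1}$. Leaving out $n_q$ prevents any weight from being counted twice.

Write $u_e=t^ju'$ with $u'\in F_\infty$ reduced. Write $c_e=\bar c_es_e$, where $s_e$ is the longest common suffix of $c_e$ and $u'$. Then $s_e$ contains no letter $\alpha(q)_i$, and
$$|s_e|\le\|u_e\|,\qquad \mu(e)=|\bar c_e|+\|s_eu_e^{-1}\|.\tag{2}$$

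If $e$ has children $e_1,\dots,e_m$, then
$$R_e:=h_0\,c_{e_1}h_1\cdots c_{e_m}h_m\,(c_e^\circ)^{-1}=_H1,$$
where $h_i$ is the intervening $t$-free subword of $W_{p_i}$. Replacing spanned subwords by edge words, from the leaves upward, gives
$$\mathrm{Area}(y_1\cdots y_kx^{-1})\le\sum_e\mathrm{Area}_H(R_e).\tag{3}$$
Also $u_e=u_{e_m}h_mt^{-\epsilon}$, so in $\hat F$ we have
$$c_eu_e^{-1}=t^\epsilon\, c_e^\circ h_m^{-1}u_{e_m}^{-1}.\tag{4}$$

### Step 3. Arcs with one child

*If $m=1$, then $R_e=h_0c_{e_1}h_1(c_e^\circ)^{-1}$ is freely trivial.*

To see this, put $\alpha=\alpha(p)$ and $\beta=\alpha(q)$. Then $h_0$ omits $\alpha^\pm$ and $h_1$ omits $\beta^\pm$. Suppose $c_e^\circ$ is a word in the basis of $A$; the other case follows by exchanging $+$ and $-$.

* If $c_{e_1}$ is a word in the basis of $B$, then $h_0c_{e_1}$ omits $\alpha^-$ and $h_1(c_e^\circ)^{-1}$ omits $\beta^+$.
* If $c_{e_1}$ is a word in the basis of $A$, then $h_0$ omits $\alpha^-$ and $c_{e_1}h_1(c_e^\circ)^{-1}$ omits $\beta^+$.

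In both cases (N) applies. So $e$ contributes nothing to (3), and (4) gives
$$\mu(e)\le\mu(e_1)+|h_0|.\tag{5}$$

### Step 4. Branching arcs

Let $m\ge2$. Write $s_i=s_{e_i}$ and $s_0=1$. Define reduced words in $Y$ by
$$z_i=s_{i-1}h_{i-1}\bar c_{e_i}\quad(1\le i\le m),\qquad z=c_e^\circ h_m^{-1}s_m^{-1}.$$
Then $R_e=z_1\cdots z_mz^{-1}$ freely.

These are all Magnus words for $H$. Indeed, $s_{i-1}h_{i-1}$ omits both letters $\alpha(p_{i-1})^\pm$, and the edge word $\bar c_{e_i}$ omits at least one of them. The same argument with $\alpha(q)$ applies to $z$.

For $i\geq 2$, the word $u_{e_{i-1}}h_{i-1}$ is a prefix of $W_{p_{i-1}}$. Hence $|s_{i-1}|+|h_{i-1}|\le|y_{p_{i-1}}|$, and this also holds for $i=1$. From (2) and (4) we obtain
$$|z_i|\le|y_{p_{i-1}}|+\mu(e_i),\qquad \mu(e)\le|z|+\mu(e_m).\tag{6}$$

### Step 5. The estimate

For $e$ of type $(p,q)$, put
$$\nu(e)=n_p+\dots+n_{q-1}+D(q-p-1).$$
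We prove the following by induction from the leaves:

* $\mu(e)\le\tau(\nu(e))$ if $e$ is a leaf or is branching;
* $\mu(e)\le2\tau(\nu(e))$ for every arc $e$.

Leaves are immediate. If $e$ has one child, descend to the first arc $e'$ that is a leaf or is branching. It has the same type as $e$. The words $h_0$ met on the way are disjoint subwords of $W_p$. So (5) gives
$$\mu(e)\le\mu(e')+|y_p|\le2\tau(\nu(e)).$$

Now let $e$ be branching. By (6) and (1),
$$|z_i|\le3\tau(\nu(e_i))\le\tau(\nu(e_i)+2).$$
Apply (K) in $H$ to $z=_Hz_1\cdots z_m$. Since $m\le2(m-1)$, the resulting parameter satisfies
$$N_e=\sum_i\nu(e_i)+(C_H+2)m=\nu(e)-D(m-1)+(C_H+2)m\le\nu(e)-2.$$
Thus $|z|\le\tau(N_e)$ and $\mathrm{Area}_H(R_e)\le2^{\tau(\nu(e))}$. By (6),
$$\mu(e)\le3\tau(N_e)\le\tau(\nu(e)).$$
This completes the induction.

At the root, $\nu$ equals $\nu_0=\sum_{i\le k} n_i+D(k-1)$. Therefore $|x|\le2\tau(\nu_0)\le\tau(\nu_0+D)$. Since $k-1\le\tau(\nu_0)$, inequality (3) bounds the area by
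$$(k-1)2^{\tau(\nu_0)}\le2^{\tau(\nu_0+D)}.$$
This is (K) with constant $D$. ∎

## 6. Proof of Proposition 6

### 6.1 Finitely generated intersections

The next argument follows the $L^2$-independence method of Antolín and Jaikin-Zapirain [AJ].

**Lemma 7.** *Let $\Lambda=\langle\Sigma\mid r\rangle$ be torsion-free, let $\alpha$ occur in $r$, and put $M=\langle\Sigma\setminus\{\alpha\}\rangle$. If $K\le\Lambda$ is free of finite rank $k$, then $L=K\cap M$ is finitely generated.*

*Proof.* Consider the right $\Lambda$-module
$$W=\ell^2(K)\otimes_{\mathbb CK}\mathbb C\Lambda\subset\ell^2(\Lambda).$$
In the presentation complex with coefficients in $W$, the group $H_1(M;W)$ consists of the 1-cycles with zero $\alpha$-coordinate. If such a cycle bounds $\xi\in W$, then $\xi\cdot\partial r/\partial\alpha=0$.

The Fox derivative $\partial r/\partial\alpha$ is nonzero in $\mathbb Z\Lambda$, because $r$ labels an embedded loop in the Cayley graph [We]. Hence $\xi=0$ by [Ln]. Thus $H_1(M;W)\to H_1(\Lambda;W)$ is injective.

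The functions supported on $KM$ form a direct summand of the $M$-module $W$, isomorphic to $\ell^2(K)\otimes_{\mathbb CL}\mathbb CM$. By Shapiro's lemma, $H_1(L;\ell^2K)\to H_1(\Lambda;W)$ is therefore injective. This map factors through $H_1(K;\ell^2K)\subset(\ell^2K)^k$.

Let $L'$ be a free factor of $L$ of finite rank $n$. Then
$$H_1(L';\ell^2K)=\ker\big((\ell^2K)^n\to\ell^2K\big)$$
has von Neumann dimension at least $n-1$. It injects into $H_1(L;\ell^2K)$, and hence into $(\ell^2K)^k$. The composite is given by a matrix over $\mathbb ZK$, so it is bounded and $K$-equivariant. Thus $n\le k+1$, and $L$ has finite rank. ∎

### 6.2 A graph of CAT(0) groups

Let $(\gamma,\delta)=(\alpha^+,\beta^-)$ be exceptional, and apply Theorem H to $H$. The element $b$ has infinite order in $P$, since its image $g$ or $z$ has infinite order in $H$.

*In case 2 we may assume that $a$ has nonzero exponent sum in $R$.* Suppose that the sum is zero. Rewrite a conjugate of $R$ as a cyclically reduced word $R'$ in $b_i=a^{-i}ba^i$, for $0\le i\le d$, involving both $b_0$ and $b_d$. The group $\langle b_0,\dots,b_d\mid R'\rangle$ embeds in $P$ as the base of an HNN extension.

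We have $d\ne0$ because $b$ has infinite order. The relation $b_1^m=b_0^n$ and the Freiheitssatz then force $d=1$. So $\tilde r$ is conjugate to $R'(gzg^{-1},f^{-1}zf)$. Neither argument lies in $F_0$, since free factors are malnormal. This puts us in case 1, which proves the claim.

Now put
$$U=\langle F_0,f\rangle\le F_\gamma,\qquad V=\langle F_0,g\rangle\le F_\delta.$$
Since $F_0$ is a proper free factor of each, comparing ranks gives $U=F_0*\langle f\rangle$ and $V=F_0*\langle g\rangle$. Define
$$E=\begin{cases}F_0*P,\quad\text{with } f=a,\ g=b,&\text{in case 1},\\[2pt] (F_0*_{z=b}P)*\langle f\rangle,\quad\text{with } g=f^{-1}a,&\text{in case 2.}\end{cases}$$
The maps $U\to E$ and $V\to E$ are injective, because their composites with $E\to H$ are. Comparing presentations gives
$$H=F_\gamma*_UE*_VF_\delta .$$
Since $A\le F_\gamma$ and $B\le F_\delta$, we obtain:

> **(S)** $\hat G$ is the fundamental group of a graph of groups with vertex groups $F_\gamma,E,F_\delta$ and finitely generated free edge groups $U$, $V$ and $A\cong B$.

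Linton's primitive extension groups [Li2] have decompositions of this kind.

If a space $\mathcal Y$ maps to a tree, write $\mathcal Y|_T$ for the preimage of a subtree $T$.

**Lemma 8.** *The group $E$ acts geometrically on a CAT(0) tree of spaces $\mathcal Y\to S_E$ with the following properties.*

1. *The vertex spaces are trees, joined by flat strips or intervals. Edge stabilizers are cyclic or trivial.*
2. *Preimages of subtrees are closed and convex.*
3. *There are subtrees $S_U,S_V$ such that $U$ and $V$ act cocompactly on $\mathcal Y|_{S_U}$ and $\mathcal Y|_{S_V}$, respectively.*

*Proof.* Choose a nonzero homomorphism $\chi:P\to\mathbb Z$. Then $\chi(b)\ne0$. In case 1 this follows from $a^m=b^n$, and in case 2 from the assumption on the exponent sum. In case 2 it follows that $m=n$. So in both cases $\zeta=b^n$ is central and $\chi(\zeta)\ne0$.

Hence $\ker\chi\times\langle\zeta\rangle$ has finite index in $P$, and $\ker\chi$ is finitely presented. As $P\le H$, this kernel is free by [Bi]. Thus $P/\langle\zeta\rangle$ is finitely generated and virtually free. It therefore acts cocompactly, without inversions and with finite stabilizers, on a tree $S_P$ [KPS].

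The stabilizers in $P$ are infinite cyclic and contain $\langle\zeta\rangle$ with finite index. The element $b$ fixes a vertex $o'$. The group $P$ acts geometrically on $S_P\times\mathbb R$, translating the second factor by a nonzero multiple of $\chi$.

Let $\Gamma_0$ be the Cayley tree of $F_0$, regarded as the space over a new vertex $o$. Build $\mathcal Y$ from the $E$-translates of $\Gamma_0$ and $S_P\times\mathbb R$ by making the following attachments equivariantly.

* In case 1, join $\Gamma_0$ to $\{o'\}\times\mathbb R$ by an interval.
* In case 2, scale $\mathbb R$ so that $b$ and $z$ have equal translation lengths. Join the axis of $z$ in $\Gamma_0$ to $\{o'\}\times\mathbb R$ by a flat strip. Also join $\{o'\}\times\mathbb R$ to $f\Gamma_0$ by an interval.

These are isometric gluings along closed convex subspaces in the pattern of a tree. So $\mathcal Y$ is CAT(0), and properties 1 and 2 hold [BH, II.11].

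Each of $U,V$ has the form $J=\langle F_0,h\rangle$, with $h=f$ or $h=g$. The interior vertices of $[o,ho]$ lie in a single translate $wS_P$, and $w\zeta w^{-1}\in J$:

* In case 1, take $w=1$ and use $\zeta=a^m=b^n$.
* In case 2 with $h=f$, the segment is $o,o',fo$. Take $w=1$ and use $\zeta=z^n\in F_0$.
* In case 2 with $h=g$, the interior vertices lie in $f^{-1}S_P=gS_P$. Take $w=g$.

The union $S_J=J\cdot[o,ho]$ is a $J$-cocompact subtree. For each of its vertices, the stabilizer in $J$ has finite index in the stabilizer in $E$. The same then holds for its edges. This proves property 3. ∎

**Proof of (a).** By Lemma 8, the vertex groups in (S) have at most quadratic Dehn functions, and the edge groups are undistorted in the vertex groups. Given a trivial word of length $\ell$, remove its $O(\ell)$ edge crossings in pairs by Britton's lemma. Each removal multiplies the length by at most a constant, and costs area at most quadratic in the current length. The final word lies in a vertex group. The total area is $2^{O(\ell)}$. ∎

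### 6.3 Retractions

We adapt Mitra's construction of retractions in trees of spaces [Mi]. A map is *coarsely Lipschitz* if $d(\rho p,\rho p')\le Cd(p,p')+C$ for some $C$. All groups here are torsion-free, so proper actions are free.

We use two standard facts.

* **(F1)** A finitely generated group acting cocompactly on a tree with finitely generated edge stabilizers has finitely generated vertex stabilizers.
* **(F2)** In a proper action, if closed sets $Z_1,Z_2$ are cocompact under subgroups $L_1,L_2$, then $Z_1\cap Z_2$ is cocompact under $L_1\cap L_2$.

Let a finitely generated free group $Q$ act geometrically on a geodesic space $Z$. Let $L$ be a finitely generated subgroup of both $Q$ and a finitely generated group $M$. A *gate for $(Q,L)$* is an $L$-equivariant coarsely Lipschitz map $\rho:Z\to M$ with this property: there is an $L$-cocompact set $Z_0\subset Z$ to which every point can be joined by a path on which $\rho$ is constant.

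**Lemma 9.** *Let $\rho$ be a gate and fix $p\in Z$. For $q\in Q$, let $\pi(q)$ be a point of $L$ nearest to $q$ in the Cayley tree of $Q$. Then $d_M(\rho(qp),\pi(q))$ is bounded independently of $q$.*

*Proof.* The space $Z$ is quasi-isometric to the Cayley tree of $Q$, in which $L$ is quasiconvex. So every path from $qp$ to $Z_0$ passes uniformly close to $\pi(q)p$. Choose such a path on which $\rho$ is constant. Then $\rho(qp)$ is uniformly close to $\rho(\pi(q)p)=\pi(q)\rho(p)$. ∎

Now let $\Lambda$ be the fundamental group of a finite graph of groups with finitely generated free edge groups, and let $S$ be its Bass–Serre tree. Suppose that, equivariantly, each vertex stabilizer $\Lambda_v$ acts geometrically on a CAT(0) space $\mathcal X_v$. Suppose also that each incident edge stabilizer $\Lambda_e$ acts cocompactly on a closed convex subspace $Z_{e,v}\subset\mathcal X_v$.

For each edge $e=vv'$, choose equivariantly one $\Lambda_e$-orbit of pairs in $Z_{e,v}\times Z_{e,v'}$. Join each pair by a unit interval, called a *rung*. This gives a tree of spaces $\mathcal X\to S$. We give each $\mathcal X|_T$ its path metric.

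Let $M\le\Lambda$ be finitely generated. Let $T\subset S$ be an $M$-cocompact subtree whose edge stabilizers $M_e$ are finitely generated. Call a vertex $v\in T$ *good* if there is an $M_v$-equivariant coarsely Lipschitz map $\rho_v:\mathcal X_v\to M$ whose restriction to $Z_{e,v}$ is a gate for $(\Lambda_e,M_e)$, for every edge $e$ of $T$ at $v$.

**Lemma 10.**

1. *If all vertices of $T$ are good, there is an $M$-equivariant coarsely Lipschitz map $\mathcal X|_T\to M$.*
2. *If $\mathcal X_v$ is a tree, then $v$ is good.*
3. *For the splitting (S), with Cayley trees and copies of $\mathcal Y$ as vertex spaces, every vertex of $T$ is good.*

*Proof.* (1) Choose $\rho_v$ on orbit representatives and extend equivariantly. By Lemma 9, the images of the two ends of a rung over $e$ are a bounded distance apart. There are finitely many $M$-orbits of vertices and edges in $T$, so all constants are uniform. Extend the map over each rung using one of its endpoints.

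(2) By (F1), $M_v$ is finitely generated. The edges of $T$ at $v$ fall into finitely many $M_v$-orbits. So there is an $M_v$-cocompact subtree $Z_v\subset\mathcal X_v$ meeting all the corresponding $Z_{e,v}$.

Let $\rho_v$ be nearest-point projection to $Z_v$, followed by an equivariant quasi-isometry $Z_v\to M_v$. For $p\in Z_{e,v}$, the segment from $p$ to its projection lies in $Z_{e,v}$, and $\rho_v$ is constant on it. The segment ends in $Z_v\cap Z_{e,v}$, which is $M_e$-cocompact by (F2).

(3) It remains to treat a vertex with $\mathcal X_v$ a copy of $\mathcal Y$. Identify $\Lambda_v$ with $E$, and put $L=M_v$, which is finitely generated by (F1). Each $Z_{e,v}$ equals $\mathcal Y|_{S_e}$, where $S_e$ is a translate of $S_U$ or $S_V$. Choose an $L$-cocompact subtree $T_L\subset S_E$ meeting $S_e$ for every edge $e$ of $T$ at $v$.

The edge stabilizers of $S_E$ are cyclic or trivial, and its vertex spaces are trees. So parts (1) and (2), applied to $L\le E$, give an $L$-equivariant coarsely Lipschitz map
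$$\rho':\mathcal Y|_{T_L}\to L.$$
Here we take the rungs to be segments crossing the strips. We extend $\rho'$ over each open strip by sliding to one side, chosen equivariantly. The rungs cut the strips into rectangles of bounded size, so the extension is still coarsely Lipschitz.

By construction there is an $L$-cocompact set $Z$, the union of the subtrees chosen in (2), with the following property. Every $p\in\mathcal Y|_{T_L}$ is joined to $Z$ by a path on which $\rho'$ is constant, and this path lies over the smallest closed cell of $S_E$ containing the image of $p$.

Let $\sigma:\mathcal Y\to\mathcal Y|_{T_L}$ be the CAT(0) nearest-point projection, and put $\rho_v=\rho'\circ\sigma$. This map is $L$-equivariant and coarsely Lipschitz.

Let $p\in\mathcal Y|_{S_e}$. If $\sigma(p)\ne p$, then $\sigma(p)$ lies over the vertex of $T_L$ nearest to the image of $p$. That vertex belongs to $S_e$, because $S_e$ meets $T_L$. By convexity, $[p,\sigma(p)]\subset\mathcal Y|_{S_e}$, and $\sigma$ is constant on this segment.

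Follow the segment by the path from $\sigma(p)$ to $Z$. The resulting path stays in $\mathcal Y|_{S_e}$, and $\rho_v$ is constant on it. It ends in $Z\cap\mathcal Y|_{S_e}$, which is $M_e$-cocompact by (F2). So $\rho_v$ restricts to a gate. ∎

### 6.4 Proof of (b)

Let $\mathcal X\to S$ be the tree of spaces for (S). Fix a point $p_0$ over a vertex $o\in S$.

Suppose $x=_Guyv$, where $x$ and $y$ are Magnus words. Let $M$ and $M'$ be Magnus subgroups of $\hat G=\langle X,t\mid r\rangle$, each omitting a single generator, in whose bases $x$ and $y$ are respectively written. There are finitely many choices of $M$ and $M'$, so all constants below are uniform.

By Lemma 7, both groups act on $S$ with finitely generated edge stabilizers. Let $T$ be the convex hull of $Mo$. It is $M$-cocompact.

*Claim: for every prefix $y'$ of $y$, the vertex $y'o$ is within a bounded distance of $[o,yo]$.*

Map the Cayley tree of $M'$ to $S$ by $w\mapsto wo$, sending edges to geodesics. For an edge $e$ of the image, the Cayley edges whose images contain $e$ form finitely many $M'_e$-orbits. Since $M'_e$ is finitely generated, their convex hull is $M'_e$-cocompact. The image of this hull therefore lies within a bounded distance of $e$. The bound is uniform, because the image of the Cayley tree has finitely many $M'$-orbits of edges.

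Whenever the image of $[1,y]$ leaves $[o,yo]$, it leaves and returns through the same edge $e$. The part of $[1,y]$ in between lies in the corresponding hull. This proves the claim.

Fix a path from $p_0$ to $\alpha p_0$ for each generator $\alpha$. The word $uyv$ then determines a path in $\mathcal X$ from $p_0$ to $xp_0$ of length $O(|u|+|y|+|v|)$.

The vertices $uo$ and $uyo=xv^{-1}o$ are within $O(|u|+|v|)$ of $T$. The same therefore holds for the segment between them. By the claim, the whole path projects into the $d$-neighbourhood of $T$, for an integer
$$d=O(|u|+|v|+1).$$

Suppose $d\geq 1$, and consider a visit of the path to a vertex space at distance $d$ from $T$. It enters and leaves by rungs over the same edge $e$. The group $\hat G_e$ acts cocompactly on a convex subspace of each adjacent vertex space. So we can replace the visit, together with its two rungs, by a path in the vertex space nearer to $T$ that is at most a constant factor longer.

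Doing this for all such visits reduces $d$ by one and multiplies the total length by at most a constant. After $d$ rounds we have a path in $\mathcal X|_T$ from $p_0$ to $xp_0$ of length at most
$$2^{O(|u|+|v|+1)}(|y|+1).$$

Lemma 10 gives an $M$-equivariant coarsely Lipschitz map $\rho:\mathcal X|_T\to M$. Since $\rho(xp_0)=x\rho(p_0)$, the length of $x$ in $M$ satisfies a bound of the same form. By the Freiheitssatz, that length is $|x|$. This proves (b). ∎

This completes the proof of Proposition 6, and with it the proofs of Theorems 2, A and B.
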